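\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ar}{\mathrm{ar}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Special values of quaternionic modular forms}
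\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected quaternionic group over $\Q$ with a rational Heisenberg parabolic subgroup, for example split $G_2$ or $E_8$ of rank four. A special point of its symmetric space determines a definite quaternion algebra, and a quaternionic modular form on $G$ restricts to an algebraic modular form on the norm one group of this algebra. We consider cusp forms of any level and any weight $\ell\geq2$, orthogonal to those whose Fourier coefficients all vanish. We prove that such a form has algebraic Fourier coefficients if and only if the Hecke components of the restrictions of its translates become algebraic after division by the Petersson norms of the corresponding elliptic newforms of weight $2\ell+2$. This is the quaternionic counterpart of Shimura's theorem on values at CM points. We also show that these norms cannot be replaced by a single period.
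\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There are two ways to recognize an arithmetic holomorphic modular form. One may ask that its Fourier coefficients be algebraic, or that its values at CM points be algebraic multiples of the periods of CM abelian varieties. By the theory of complex multiplication, the two conditions are equivalent \cite{Sh00,Ha86}. This equivalence lies behind many algebraicity theorems for $L$-values, beginning with \cite{Da}.

The \emph{quaternionic modular forms} of Gross--Wallach \cite{GW} and Gan--Gross--Savin \cite{GGS} are not holomorphic, and most of the groups that carry them have no Shimura variety. Still, the first condition makes sense for them: explicit Fourier expansions are obtained in \cite{Po20} for the exceptional and orthogonal groups, and in \cite{HMY} for $\Un(2,n)$. Pollack proves that forms with algebraic coefficients span the cusp forms on $G_2$ in even weight at least $6$ \cite{Po22}, and on the rank four groups of types $F_4$, $E_6$, $E_7$, $E_8$ \cite{Po24}. To our knowledge, no counterpart of the second condition has been found for these forms.

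The problem of recognizing arithmetic non-holomorphic forms by their values or periods has been studied in two other settings. Following Carayol \cite{Ca}, Green, Griffiths and Kerr \cite{GGK} consider automorphic cohomology classes for $\SU(2,1)$ and $\mathrm{Sp}_4$ which are Penrose transforms of holomorphic forms. They show that the CM values are algebraic up to a period depending only on the CM type. In response to a question of Piatetski-Shapiro, Harris \cite{Ha14} gives a rationality criterion for sufficiently regular coherent cohomology of unitary Shimura varieties. It uses integrals over a subgroup, with period invariants that depend on the representations of both groups. In this paper we solve the problem for quaternionic cusp forms. The periods turn out to be Petersson norms of elliptic newforms, and they depend neither on the quaternionic form nor on the group.

To state the result, let $G$ be a simply connected simple $\Q$-group such that $G(\R)$ is one of
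\[\SU(2,n)\ (n\geq1),\quad \mathrm{Spin}(4,n)\ (n\geq3),\quad G_{2,2},\quad F_{4,4},\quad E_{6,4},\quad E_{7,4},\quad E_{8,4}.\]
We assume that $G$ has a Heisenberg parabolic subgroup over $\Q$. The stabilizer of a point $x$ of the symmetric space $X$ has a distinguished normal subgroup $H_x\simeq\SU(2)$. A quaternionic modular form of weight $\ell$ is a function $F(x,g)$ on $X\times G(\A_f)$, whose value lies in the $(2\ell+1)$-dimensional representation $\VV_x$ of $H_x$.

We call $x$ \emph{special} if $H=H_x$ is defined over $\Q$. Such points are dense in $X$, and $H$ is the norm one group of a definite quaternion algebra. For each $g\in G(\A_f)$, the function $h\mapsto F(x,hg)$ on $H(\A_f)$ is an algebraic modular form in the sense of Gross \cite{Gr}. The Jacquet--Langlands correspondence attaches to each irreducible constituent $\sigma$ of the space of these forms a newform $f_\sigma$ of weight $2\ell+2$. We put
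\[\|f_\sigma\|^2=\int_{\Gamma\backslash\fr H}|f_\sigma(u+iy)|^2y^{2\ell}\,du\,dy,\]
where $\Gamma$ is any congruence subgroup fixing $f_\sigma$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $F$ be a quaternionic cusp form on $G$ of weight $\ell\geq2$ and any level, and let $x$ be a special point.
\begin{enumerate}
\item Suppose that $F$ has algebraic Fourier coefficients, and is orthogonal to the cusp forms whose Fourier coefficients all vanish. Then for every $g\in G(\A_f)$ there is a finite decomposition
\begin{equation}\label{eq:intro}
F(x,hg)=\sum_\sigma\|f_\sigma\|^2\,\varphi_\sigma(h),\qquad h\in H(\A_f),
\end{equation}
in which $\varphi_\sigma$ is $\sigma$-isotypic and takes algebraic values.
\item Conversely, suppose that for one prime $q$ such a decomposition exists for every $g\in G(\Q_q)$. Then $F$ has algebraic Fourier coefficients.
\end{enumerate}
\end{thm}

Thus the coordinates of $F(x,g)$ are $\Qb$-linear combinations of Petersson norms, with no extra power of $\pi$. For $F_4$ and $E_n$ of rank four and $\ell$ large, every sum of the shape \eqref{eq:intro} occurs. In particular, the values of one form on one Hecke orbit can have transcendental ratios (Corollary \ref{cor:trans}), in contrast with the scalar-valued holomorphic case.

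\begin{rmk}
We comment on the hypotheses.
\begin{enumerate}
\item The orthogonality condition is empty for the groups attached to cubic norm structures over $\Q$, since on them a cusp form is determined by its Fourier coefficients \cite[\S3.2]{Po24}. These groups include split $G_2$ and the rank four groups of types $F_4$ and $E_n$. If there are non-zero cusp forms with vanishing coefficients, the condition clearly cannot be dropped.
\item We do not treat $\ell=1$ or non-cuspidal forms. We work over $\Qb$, and do not prove a reciprocity law for the Galois action.
\end{enumerate}
\end{rmk}

The proof of Theorem \ref{thm:intro} has two parts.
\begin{itemize}
\item On $\Un(2,1)$, we show that the quaternionic cusp forms are spanned by twists of theta lifts of holomorphic forms on $\Un(3,1)$. For the lift of an algebraic form, the special values have the required shape up to one constant, and the Fourier coefficients are algebraic up to another. We never evaluate the archimedean integrals which define these constants. Instead, we read off their ratio from a single explicit lift from $\SL_2$.
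\item In general, $H$ and any rational long root subgroup of $G$ generate a group of type $\SU(2,1)$. The restriction of $F$ to it may have non-generic components, which the Fourier coefficients do not see. We remove them by averaging over a compact unipotent group. Then we vary the root subgroup, to show that the forms satisfying \eqref{eq:intro} for all $g\in G(\Q_q)$ make up a $G(\A_f)$-module.
\end{itemize}

\begin{rmk}
The use of see-saw identities to prove rationality theorems goes back to Shimura and to Harris--Kudla \cite{HK}. The Petersson norm of a dominant elliptic form also occurs in the triple product periods of \cite{HK}, and in the periods for $\mathrm{GSp}_4$ studied in \cite{LR}. The lift from $\SL_2$ used below is the lift from $\Un(1,1)$ of \cite{HMY}, where it provides examples with algebraic Fourier coefficients. The finiteness of the sums that arise on restricting a quaternionic form to a subgroup has been used by Pollack, for instance in \cite{Po22}.
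\end{rmk}

The paper is arranged as follows. Section \ref{sec:prelim} introduces special points and their periods. Section \ref{sec:forms} recalls the Fourier expansion and studies the restriction to $\SU(2,1)$. The main work is in Section \ref{sec:U21}, which treats $\Un(2,1)$. We pass to a general group in Section \ref{sec:general}, and give the application to transcendence in Section \ref{sec:trans}.

\section{Preliminaries on quaternionic groups}\label{sec:prelim}

We view $\Qb$ inside $\C$, and write $[J]=J(\Q)\backslash J(\A)$ for a $\Q$-group $J$. A \emph{$\Qb$-structure} on a complex vector space $S$ is a $\Qb$-subspace $S_0$ with $S_0\otimes_{\Qb}\C=S$. Recall that an admissible representation over $\Qb$ with semisimple complexification is semisimple, and that the isotypic components of its complexification are defined over $\Qb$. We will often use the following observation.

\begin{lemma}\label{lem:linear}
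Let $S$ be a complex vector space spanned by a $\Qb$-subspace $S_0$. Let $T_i:S\to U_i$ be a jointly injective family of linear maps, each sending $S_0$ into a $\Qb$-structure $U_{i,0}$ of $U_i$. Then $S_0$ is a $\Qb$-structure on $S$, and $S_0=\bigcap_iT_i^{-1}(U_{i,0})$.
\end{lemma}
\begin{proof}
Write $s=\sum_jc_js_j$, where $s_j\in S_0$ and $c_1=1,c_2,\dots$ are linearly independent over $\Qb$. If $T_is\in U_{i,0}$ for all $i$, then $T_is_j=0$ for $j>1$, so $s_j=0$ for $j>1$. This gives the second assertion, and the case $s=0$ gives the first.
\end{proof}

\subsection{Special points}\label{ss:special}
Let $G$ and $X$ be as in the introduction. Fix a rational Heisenberg parabolic subgroup $P$, with unipotent radical $N$. The center $Z$ of $N$ is a long root subgroup, and we fix a rational generator $z$ of its Lie algebra.

For $x\in X$, let $K_x$ be the stabilizer, $\theta_x$ the Cartan involution, and $\fr g_\R=\fr k_x\oplus\fr p_x$ the Cartan decomposition. Then $K_x=H_x\cdot L_x$ is an almost direct product, where $H_x\simeq\SU(2)$ is attached to a compact long root, and $\fr p_{x,\C}\simeq\C^2\boxtimes U_x$ for a representation $U_x$ of $L_x$ \cite{GW}. For the spin groups, we fix a $G(\R)$-equivariant choice of the factor $H_x$. Note that $\theta_x$ is conjugation by $-1\in H_x$.

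\begin{defi}
A point $x\in X$ is \emph{rational} if $\theta_x$ is defined over $\Q$, and \emph{special} if $H_x$ is defined over $\Q$.
\end{defi}

Special points are rational. They are also dense. Indeed, a root line of $\fr h_{x,\C}$ is a point of the rational variety $G/P$, so it can be approximated by a line defined over $\Q(i)$. This line and its complex conjugate generate a rational subalgebra, which is conjugate to $\fr h_x$ by an element of $G(\R)$ close to $1$.

\begin{lemma}\label{lem:subgroup}
Let $x$ be special, and let $Z'$ be a $G(\Q)$-conjugate of $Z$. There exist an imaginary quadratic field $E$, a Hermitian space $V=V^+\oplus V^-$ over $E$ with $V^+$ of signature $(2,0)$ and $V^-$ of signature $(0,1)$, and a $\Q$-homomorphism $\iota:\SU(V)\to G$ with finite kernel, such that $\iota(\SU(V^+))=H_x$ and the image of $\iota$ is generated by $H_x$ and $Z'$.
\end{lemma}
\begin{proof}
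Let $z'$ generate the Lie algebra of $Z'$, and let $\fr g_1$ be the Lie algebra generated by $\fr h_x$ and $z'$. It is rational, and it is $\theta_x$-stable because it is $H_x$-stable. The long root elements $z'$ and $\theta_xz'$ are not orthogonal for the Killing form, so they generate a $\theta_x$-stable subalgebra $\fr s\simeq\fr{sl}_2$. The plane $\fr s_\C\cap\fr p_{x,\C}$ is spanned by two elements $Y,\overline Y$ of the minimal nilpotent orbit $\mathcal O$.

All the $K_{x,\C}$-orbits in $\mathcal O\cap\fr p_{x,\C}$ are cones of dimension $\frac12\dim\mathcal O$ \cite{KR}. Since the projectivization of $\mathcal O$ is closed, their projectivizations are closed. Hence the line $\C Y$ is stable under a Borel subgroup of $K_{x,\C}$, and $Y$ is a root vector for a compact Cartan subalgebra. Its root is long, and pairs to $\pm1$ with the coroot of $H_x$. Thus $\fr g_{1,\C}$, which is generated by $\fr h_x$, $Y$ and $\overline Y$, is isomorphic to $\fr{sl}_3$, and $\fr g_{1,\R}\simeq\fr{su}(2,1)$.

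The simply connected $\Q$-group with Lie algebra $\fr g_1$ is isotropic, so it is the special unitary group of a Hermitian space $V$. We take for $V^\pm$ the eigenspaces of $-1\in H_x$.
\end{proof}

\subsection{Algebraic modular forms and their periods}
For $x\in X$, let $\VV_x\subset\Sym^\ell\fr h_{x,\C}\subset\Sym^\ell\fr g_\C$ be the irreducible $H_x$-submodule of dimension $2\ell+1$. If $x$ is rational, then $\VV_x$ is defined over $\Qb$.

Let $x$ be special, and write $H=H_x=\SL_1(B)$ with $B$ a definite quaternion algebra. Denote by $M(H)$ the space of smooth functions $\varphi:H(\A_f)\to\VV_x$ with $\varphi(\gamma h)=\gamma\varphi(h)$ for $\gamma\in H(\Q)$. The functions with algebraic values form a $\Qb$-structure, with isotypic decomposition $\bigoplus_\sigma M(H,\Qb)_\sigma$.

Each $\sigma$ occurs in the restriction of an automorphic representation of $B^\times$, which after a twist corresponds to a newform $f_\sigma$ of weight $2\ell+2$. Rankin's formula gives
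\begin{equation}\label{eq:rankin}
\|f_\sigma\|^2\in\pi^{-2\ell-3}L^\Sigma(1,\sigma,\Ad)\cdot\Qb^\times
\end{equation}
for every large finite set of places $\Sigma$. So the class of $\|f_\sigma\|^2$ modulo $\Qb^\times$ depends only on almost all local components of $\sigma$.

\begin{defi}
We set $M(H)^{\ar}=\bigoplus_\sigma\|f_\sigma\|^2M(H,\Qb)_\sigma$. It is a second $H(\A_f)$-stable $\Qb$-structure on $M(H)$.
\end{defi}

\section{Quaternionic modular forms and their restrictions}\label{sec:forms}

\subsection{Fourier coefficients}
Consider functions $F$ on $X\times G(\A_f)$ such that $F(y,g)\in\VV_y$ and $F(\gamma y,\gamma g)=\gamma F(y,g)$ for $\gamma\in G(\Q)$. Given a base point $x$, they correspond to the $K_x$-equivariant functions
\[F^x:[G]\to\VV_x,\qquad F^x(g_\infty g_f)=g_\infty^{-1}F(g_\infty x,g_f).\]
The \emph{Schmid operator} $D$ is the derivative along $\fr p_x$, followed by the projection of $\VV_x\otimes\fr p_{x,\C}^\vee$ onto $\Sym^{2\ell-1}\C^2\boxtimes U_x$.

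\begin{defi}
A \emph{quaternionic cusp form of weight $\ell$} is a function $F$ as above such that $F^x$ is a cuspidal automorphic form and $DF^x=0$. We denote their space by $S_\ell(G)$. For $g\in G(\A_f)$ we write $gF$ for the right translate. For a special point $x$, we write $F|_H\in M(H)$ for the function $h\mapsto F(x,h)$.
\end{defi}

Let $z_y$ be the orthogonal projection of $z$ to $\fr h_y$. Using the Killing form and its extension to $\Sym^\ell\fr g_\C$, we attach to $F$ the scalar function
\[F^\flat(y,g)=|z_y|\cdot\bigl(F(y,g),z_y^\ell\bigr).\]
Up to an algebraic constant, this is the middle component of $F$ in the notation of \cite{Po20}, divided by the factor $\nu^\ell|\nu|$, where $\nu$ is the character by which $P$ acts on $z$. The known formulas for the generalized Whittaker functions then read as follows.

\begin{thm}[\cite{Po20}; \cite{HMY,KO} for the unitary groups]\label{thm:whit}
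Let $x\in X$ and $M=P\cap\theta_xP$, so that $X=N(\R)M(\R)^0x$. There is a non-zero vector $r\in(\fr n/\fr z)_\C$ with the following properties.
\begin{enumerate}
\item The lines $\C\Ad(m)r$, for $m\in M(\R)^0$, form a connected complex submanifold $\mathcal D$ of the projective space. No non-zero real linear form on $(\fr n/\fr z)_\R$ vanishes on all of them.
\item Let $\chi\neq1$ be a unitary character of $N(\R)$, and put $\kappa_\chi(m)=|d\chi(\Ad(m)r)|$. The $(N(\R),\chi)$-equivariant solutions of moderate growth of $D\mathcal W=0$ form a space of dimension at most one. If it is non-zero, then $\kappa_\chi$ has no zero, and the space has a generator $\mathcal W_\chi$ with
\[\mathcal W_\chi^\flat(nmx)=\chi(n)K_0(\kappa_\chi(m)),\]
where $K_0$ is the Bessel function.
\end{enumerate}
\end{thm}

Here $\mathcal D$ is the Hermitian symmetric domain of $M$; it is a point for $\SU(2,1)$. For a character $\chi\neq1$ of $[N]$, let $F_\chi$ be the $\chi$-component of $F$ along $N$. We define the \emph{Fourier coefficients} of $F$ by
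\[F_\chi(\,\cdot\,,g)=a_\chi(F;x,g)\,\mathcal W_{\chi_\infty},\]
with $a_\chi=0$ if there is no $\mathcal W_{\chi_\infty}$.

\begin{defi}
We say that $F$ has \emph{algebraic Fourier coefficients} if $a_\chi(F;x,g)\in\Qb$ for all $\chi\ne1$ and $g\in G(\A_f)$, where $x$ is a rational point.
\end{defi}

This does not depend on $x$. If $x'=nmx$ is also rational, then the Levi subgroup $nMn^{-1}$ is rational. Hence $n\in N(\Q)$, and $a_\chi(F;x',g)$ is the product of $a_\chi(F;x,g)$ with the root of unity $\chi_\infty(n)$. In particular, we recover the notion used in \cite{Po22,Po24,HMY}.

\subsection{Restriction to $\SU(2,1)$}
Let $\Pi_\ell$ be the discrete series representation of $\Un(2,1)$ with Harish-Chandra parameter $(\ell,-\ell;0)$. It is the generic member of its packet, and its $\Un(2)\times\Un(1)$-types are
\begin{equation}\label{eq:Ktypes}
(\ell+i,-\ell-j;\,j-i),\qquad i,j\geq0,
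\end{equation}
each with multiplicity one. Any non-zero solution of $DF=0$ on $\SU(2,1)$ generates $\Pi_\ell$. Indeed, consider the universal module generated by $\VV_x$ subject to the Schmid relations. Its $k$th graded piece is a quotient of $\Sym^{2\ell+k}\C^2\boxtimes\Sym^kU_x$, and it maps onto $\Pi_\ell$. By \eqref{eq:Ktypes}, it equals $\Pi_\ell$.

Fix a special point $x$. Let $G_1=\SU(V)$ be attached to $x$ and $Z$ by Lemma \ref{lem:subgroup}, and let $N_1\subset N$ be its maximal unipotent subgroup with center $Z$.

\begin{prop}\label{prop:restrict}
If $F\in S_\ell(G)$, then its pullback $F|_{G_1}$ lies in $S_\ell(G_1)$. We have $a_\chi(F;x,g)=0$ when $\chi$ is trivial on $N_1$. For $\chi_1\neq1$ and $g\in G_1(\A_f)$,
\begin{equation}\label{eq:restrict}
a_{\chi_1}(F|_{G_1};x,g)=\sum_{\chi|_{N_1}=\chi_1}a_\chi(F;x,g),
\end{equation}
and only finitely many terms are non-zero. Here $\flat$ is defined on $G_1$ using the Killing form of $G$.
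\end{prop}
\begin{proof}
The Schmid equations of $G_1$ are among those of $G$, because the two groups share $H_x$. So $F|_{G_1}$ is a bounded solution. It generates copies of $\Pi_\ell$, and is therefore an automorphic form.

Let $a_t$, $t>0$, be the one-parameter group generated by $[z,\theta_xz]$, normalized by $\Ad(a_t)z=t^2z$. It is central in the Levi subgroups of both groups. Suppose that $a_\chi(F;x,g)\neq0$, and put $\chi_1=\chi|_{N_1}$. The restriction of $\mathcal W_\chi$ to $G_1(\R)$ is an $(N_1(\R),\chi_1)$-equivariant solution, and
\[\mathcal W_\chi^\flat(a_tx)=K_0(t\kappa_\chi(1)).\]
If $\chi_1$ were trivial, the Casimir operator would give an Euler equation in $t$, which $K_0$ does not satisfy. Hence $\chi_1\neq1$. By Theorem \ref{thm:whit} for $G_1$, we get $\kappa_\chi(1)=\kappa_{\chi_1}(1)$, and $\mathcal W_\chi$ restricts to $\mathcal W_{\chi_1}$. Now integrate the expansion $F_Z=\sum_{\chi\neq1}F_\chi$ of the constant term along $Z$ over $[N_1]$. This gives the cuspidality and \eqref{eq:restrict}.

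For fixed $g$, the characters that occur lie in a lattice, so it remains to show that those in \eqref{eq:restrict} are bounded. Otherwise, there is a sequence $\chi_j$ of them with $\|d\chi_j\|\to\infty$, such that $-i\,d\chi_j/\|d\chi_j\|$ tends to a non-zero real linear form $\xi$. Since $\kappa_{\chi_j}(1)$ is constant, $\xi(r)=0$. But $\xi$ is a limit of nowhere vanishing holomorphic sections of $\mathcal O(1)$ on $\mathcal D$. By Hurwitz's theorem it vanishes on all of $\mathcal D$, contrary to Theorem \ref{thm:whit}(1).
\end{proof}

\section{Special values on $\Un(2,1)$}\label{sec:U21}

Let $V=V^+\oplus V^-$ be as in Lemma \ref{lem:subgroup}, with corresponding point $x$. Put $H=\SU(V^+)$ and $\VV=\VV_x$. After rescaling the Hermitian form, we can write
\[V=Eb\oplus V_0\oplus Eb',\qquad \ip{b}{b'}=1,\qquad V^-=E(b-b'),\]
where $b,b'$ are isotropic and orthogonal to $V_0$. In this section, $N$ is the unipotent radical of the stabilizer of $Eb$. The definitions of Section \ref{sec:forms} apply to $\Un(V)$, and we put $S=S_\ell(\Un(V))$. From now on $\ell\geq2$.

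The irreducible submodules of $S$ correspond to the cuspidal representations $\pi$ with $\pi_\infty=\Pi_\ell$. By Rogawski \cite{Ro}, they occur with multiplicity one, and \emph{the base change of such a $\pi$ is an isobaric sum of unitary cuspidal representations}. Indeed, for the remaining discrete representations, two entries of the infinitesimal character differ by $1$, which is not the case for $(\ell,0,-\ell)$.

\subsection{The theta lift from $\Un(3,1)$}
Fix a skew-Hermitian space over $E$ of signature $(3,1)$, with decompositions
\[W=W^+\oplus W^-=Ee\oplus W_0\oplus Ee'.\]
Here $W^\pm$ are definite, and $e,e'$ are isotropic and orthogonal to the plane $W_0\subset W^+$. Let $K'=\Un(3)\times\Un(1)$ be the corresponding maximal compact subgroup. Write $\fr u(W)_\C=\fr k'\oplus\fr p^+\oplus\fr p^-$, where $\fr p^+$ has the roots $\epsilon_i-\epsilon_4$.

Let $\omega$ be the Weil representation of $\Un(V)\times\Un(W)$, with the conventions of \cite{Ic}. It depends on two splitting characters of $\A_E^\times$. We denote by $\mu$ the one that governs $\Un(V)$, which is trivial on $\A^\times$, and we choose $\mu_\infty(\alpha)=\alpha/\overline\alpha$. The other one is $(\alpha/|\alpha|)^{n_0}$ at infinity, with $n_0$ odd. The decomposition of $V$ gives $\omega=\omega^+\otimes\omega^-$. At infinity we use the Fock model, and denote the vacuum vector by $1$.

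\begin{lemma}\label{lem:arch}
The theta lift of $\Pi_\ell$ to $\Un(3,1)$ is the holomorphic discrete series representation $\Pi'$ whose lowest $K'$-type $\Lambda$ has highest weight
\[(\ell-\tfrac32,\tfrac12,\tfrac12;-\ell-\tfrac52)+\tfrac{n_0}2(1,1,1;1).\]
The map $\omega_\infty\to\Pi_\ell\boxtimes\Pi'$ is non-zero on the space $\mathcal H\simeq\VV\boxtimes\Lambda$ of joint harmonics. Moreover $\mathcal H=\mathcal H^+\otimes1$, where $\mathcal H^+\subset\omega_\infty^+$ is killed by $\fr p^-$, and $1\in\omega_\infty^-$ is killed by $\fr p^+$.
\end{lemma}
\begin{proof}
By \cite{Li,Pa}, the lift is non-zero, and is the discrete series with Harish-Chandra parameter $(\ell-1,0,-1;-\ell-1)+\frac{n_0}2(1,1,1;1)$. This is $\Pi'$.

The vacuum has weight $(2,2;0)$ under $\Un(2)\times\Un(1)$. So the type \eqref{eq:Ktypes} has degree $2\ell+i+j+|i-j|$, and $\VV$ has minimal degree in $\Pi_\ell$. The second assertion follows from Howe's theory \cite{Ho}. Finally, $\VV$ has weight $(\ell-2,-\ell-2;0)$ relative to the vacuum. The last entry is zero, so the harmonics involve no variable of $V^-\otimes W$. Harmonic vectors are killed by $\fr p^-$ in $\omega^+_\infty$, and by $\fr p^+$ in $\omega^-_\infty$.
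\end{proof}

A vector of the finite part $\omega_f$ is called \emph{algebraic} if it takes algebraic values in a rational Schr\"odinger model. Partial Fourier transforms show that this notion does not depend on the model. It is preserved by the finite adelic Heisenberg group. It is also preserved by $\Un(V)(\A_f)\times\Un(W)(\A_f)$, by the formulas of \cite{Ku}, since the splitting characters are algebraic on the finite ideles.

For an irreducible representation $\rho$ of $K'$, let $S_\rho$ be the space of $\rho$-valued, $K'$-equivariant cusp forms on $\Un(W)$ killed by $\fr p^-$. We call a holomorphic form \emph{algebraic} if its values on $\Un(W)(\A_f)$ lie in a fixed $\Qb$-model of $\rho$. We need the following form of the classical theory of complex multiplication.

\begin{lemma}\label{lem:CM}
\begin{enumerate}
\item The algebraic forms make up a $\Qb$-structure on $S_\rho$.
\item Consider the Weil representation attached to a Hermitian and a skew-Hermitian space over $E$, with Fock coordinates given by rational orthogonal bases. For each $d$ there is a constant $c_d\neq0$ with the following property. If $\phi_\infty$ is a homogeneous polynomial of degree $d$ with algebraic coefficients, and $\phi$ is algebraic, then the theta distribution takes $\phi_\infty\otimes\phi$ into $c_d\Qb$.
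\end{enumerate}
\end{lemma}
\begin{proof}
The arithmetic cusp forms in the sense of \cite{Sh00,Ha86} form a $\Qb$-structure. The points of $\Un(W)(\A_f)$ are CM points, whose abelian varieties are isogenous to the fourth power of an elliptic curve with CM by $E$. Their period matrix is scalar on each of $W^\pm$, so it acts on $\rho$ by a scalar. Hence the arithmetic forms are a fixed multiple of algebraic ones, and (1) follows from Lemma \ref{lem:linear}.

For (2), we may assume that $\phi_\infty$ is a monomial and $\phi$ is a pure tensor. The value is then a product over the coordinates. A factor of degree $k$ is $\pi^{k/2}$ times an algebraic multiple of a Maass--Shimura derivative, of weight $k+\frac12$, of a unary theta series, evaluated at a point with CM by $E$. By \cite{Sh00} it lies in $\pi^{k/2}\Omega_E^{k+1/2}\Qb$, where $\Omega_E$ is the CM period of weight one. The product of these constants depends only on $d$.
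\end{proof}

Take $\rho=\Lambda^\vee$, and fix a non-zero invariant tensor $\phi_\infty\in\mathcal H\otimes\VV\otimes\rho$ defined over $\Qb$. For $\phi\in\omega_f$, let $\theta(g,g';\phi)\in\VV\otimes\rho$ be the theta kernel of $\phi_\infty\otimes\phi$. For $\Phi\in S_\rho$, set
\[\theta(\Phi,\phi)(g)=\int_{[\Un(W)]}\ip{\theta(g,g';\phi)}{\Phi(g')}\,dg',\]
where the invariant Hermitian form on $\rho$ is used.

Let $S'\subset S_\rho$ be the sum of the isotypic components that contain a non-zero theta lift of an element of $S$. Let $\mathcal T$ be the $\Qb$-span of the functions
\[(\eta\circ\det)\cdot\theta(\Phi,\phi),\]
where $\Phi\in S'$ and $\phi$ are algebraic, and $\eta$ is a character of $[\Un(1)]$ of finite order. The space $\mathcal T$ is stable under $\Un(V)(\A_f)$.

\begin{prop}\label{prop:span}
The space $\mathcal T$ is contained in $S$ and spans it over $\C$.
\end{prop}
\begin{proof}
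The Satake parameters of a representation occurring in $S'$ have exponents in $(-\frac12,\frac12)$. Those of a lift from $\Un(V_0)$ have an exponent equal to $1$. So the forms in $S'$ lift to zero on $\Un(V_0)$, and their lifts to $\Un(V)$ are cuspidal by the tower property. By Howe duality, these lifts generate $\Pi_\ell$ at infinity. Hence $\mathcal T\subset S$.

Let $\pi$ occur in $S$. Choose a finite set $\Sigma$ of non-split primes such that all the data are unramified at the other non-split primes. The compact group $\prod_{v\text{ non-split}}\Un(1)(\Q_v)$ embeds in $[\Un(1)]$. So we can twist $\pi$ by a character $\eta$, trivial at $\infty$ and at the non-split primes outside $\Sigma$, in such a way that the parameter of $\pi_v$ does not contain $\mu_v$ for $v\in\Sigma$. For these $v$, the lifts of $\pi_v$ to both four-dimensional spaces are then non-zero \cite[\S4]{GI}. The local lift to $\Un(W)$ is also non-zero at the split primes, at the unramified inert primes, and at $\infty$.

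The lift of $\pi$ to $\Un(W_0)$ vanishes, because $\Pi_\ell$ is neither a highest nor a lowest weight module. As $\dim W=\dim V+1$, we can apply \cite[Theorems 1.2(ii) and 1.3(ii)]{GQT}. They state that, under the conditions just checked, the standard $L$-function of $\pi$ twisted by the splitting character is holomorphic at $s=1$, and that the global lift is a non-zero cuspidal representation if the value there is non-zero. This value is non-zero by \cite{JS}, applied to the base change of $\pi$.

By Lemma \ref{lem:arch}, there exist $F$ in $\pi$ and $\phi\in\omega_f$ such that
\[\Phi=\int_{[\Un(V)]}\ip{\theta(g,\cdot\,;\phi)}{F(g)}\,dg\]
is a non-zero element of $S'$. Then $\ip{\theta(\Phi,\phi)}{F}=\ip\Phi\Phi\neq0$. Since $S'$ is spanned by algebraic forms, no irreducible submodule of $S$ is orthogonal to $\mathcal T$.
\end{proof}

In the next two subsections, a \emph{fixed constant} means a number that is independent of the automorphic forms and of the finite Schwartz functions.

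\subsection{Special values of the lifts}

\begin{prop}\label{prop:values}
There is a constant $c_H$ such that $F|_H\in c_HM(H)^{\ar}$ for all $F\in\mathcal T$.
\end{prop}
\begin{proof}
We may assume that $F=\theta(\Phi,\phi^+\otimes\phi^-)$. For $g\in\Un(V^+)(\A)$, the kernel factors as $\theta^+(g,g')\theta^-(g')$. By Lemmas \ref{lem:arch} and \ref{lem:CM}, the product $\Phi^+=\Phi\cdot\overline{\theta^-}$ is a holomorphic cusp form of an irreducible type $\rho^+$, and it is a fixed constant times an algebraic form.

For a $\VV$-valued algebraic modular form $\varphi$ on $\Un(V^+)$, put
\[\theta^+(\varphi,\phi^+)=\int_{[\Un(V^+)]}\ip{\theta^+(g,\cdot)}{\varphi(g)}\,dg.\]
This is a holomorphic form of type $\rho^+$. It is cuspidal, since the weight $(\ell,-\ell)$ does not occur in the correspondence for the compact pair $(\Un(V^+),\Un(W_0))$. The integral is a finite sum. So, when $\varphi$ has algebraic values, $\theta^+(\varphi,\phi^+)$ is a fixed non-zero constant times an algebraic form. The see-saw identity is
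\begin{equation}\label{eq:seesaw}
\ip{F|_{\Un(V^+)}}{\varphi}=\ip{\theta^+(\varphi,\phi^+)}{\Phi^+}.
\end{equation}

Let $\Theta\subset S_{\rho^+}$ be the span of all the $\theta^+(\varphi,\phi^+)$. An irreducible submodule of $S_{\rho^+}$ is orthogonal to $\Theta$ exactly when the corresponding cuspidal representation lifts to zero on the anisotropic group $\Un(V^+)$. By Yamana's criterion \cite{Ya}, this is decided by the local lifts and the standard $L$-function. So it depends only on the isomorphism class of the representation. Therefore $\Theta$ and $\Theta^\perp$ are sums of isotypic components, and the orthogonal projection onto $\Theta$ is defined over $\Qb$. Up to a fixed constant, we may thus replace $\Phi^+$ in \eqref{eq:seesaw} by a finite sum of forms $\theta^+(\varphi_1,\phi_1^+)$ with algebraic data.

Suppose that $\varphi$ has algebraic values and lies in an irreducible representation $\widetilde\sigma$. Only the terms with $\varphi_1\in\widetilde\sigma$ contribute. By the Rallis inner product formula \cite[Theorem 1.2]{GQT}, the product $\ip{\theta^+(\varphi,\phi^+)}{\theta^+(\varphi_1,\phi_1^+)}$ is a fixed constant times
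\begin{equation}\label{eq:rallis}
\frac{L^\Sigma(\frac32,\widetilde\sigma^\vee\times\mu)}{L^\Sigma(3,\varepsilon_E)\,\zeta^\Sigma(4)}\int_{\Un(V^+)(\Q_\Sigma)}\ip{\omega^+(g)\phi^+}{\phi_1^+}\,\overline{\ip{g\varphi}{\varphi_1}}\,dg.
\end{equation}
Here $\Sigma$ is a large finite set of primes, $\varepsilon_E$ is the quadratic character of $E$, and compact open subgroups have rational volume. The denominator is a fixed constant modulo $\Qb^\times$. The integral is a sum of products of local doubling zeta integrals, evaluated at $s=1$, where they converge. Each of these is a rational function of $p^{-s}$ whose Laurent expansion has algebraic coefficients. Hence the integral is algebraic.

It remains to treat the numerator. Let $\sigma$ be a constituent of $\widetilde\sigma|_H$. Since $\Un(V^+)$ is a subgroup of $(B^\times\times E^\times)/\Q^\times$, the base change of $\widetilde\sigma^\vee$ is that of $f=f_\sigma$, twisted by a Hecke character of finite order. Multiplying this character by $\mu$, we obtain a CM form $f'$ of weight $3$. If $a(n)$ and $a'(n)$ are the coefficients of $f$ and $f'$, then
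\[L^\Sigma(\tfrac32,\widetilde\sigma^\vee\times\mu)=L^\Sigma(3,\psi)\sum_{(n,\Sigma)=1}\frac{a(n)a'(n)}{n^{\ell+3}},\]
where $\psi$, the product of the two nebentypus characters, is odd. Thus $L^\Sigma(3,\psi)\in\pi^3\Qb$. Shimura \cite[Theorem 3]{Sh76} proves that, for a newform $f$ of weight $k$ and a form of weight $k'<k$ with algebraic coefficients, the Rankin series at an integer $m$ with $\frac{k+k'-2}2<m<k$ lies in $\pi^{k-1}\|f\|^2\Qb$. We have $k=2\ell+2$, $k'=3$ and $m=\ell+3$, and the inequalities hold because $\ell\geq2$. So the numerator of \eqref{eq:rallis} lies in $\pi^{2\ell+4}\|f_\sigma\|^2\Qb$.

We have shown that \eqref{eq:seesaw} lies in a fixed constant times $\|f_\sigma\|^2\Qb$. Hence the $\widetilde\sigma$-component of $F|_{\Un(V^+)}$ is $c_H\|f_\sigma\|^2$ times a form with algebraic values, for a fixed $c_H$. Restricting to $H$ completes the proof.
\end{proof}

\subsection{Fourier coefficients of the lifts}

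\begin{prop}\label{prop:fourier}
There is a constant $c_N$ such that the Fourier coefficients of every $F\in\mathcal T$ lie in $c_N\Qb$.
\end{prop}
\begin{proof}
We may assume that $F=\theta(\Phi,\phi)$. The rational Levi subgroup of $\Un(V)$ permutes the non-trivial characters of $[N]$ transitively, and $\mathcal T$ is stable under translation. So it suffices to study $F_\chi(x,1)$ for one character $\chi\ne1$.

\emph{Step 1: unfolding.} We use the mixed model of $\omega$ on
\[\mathcal S(W(\A))\otimes\mathcal S(V_0(\A))\otimes\omega_0,\]
where $\omega_0$ is the Weil representation attached to $V_0\otimes W_0$. The theta kernel is a sum over $(w,\xi)\in W\times V_0$. Integration over $[Z]$ leaves the isotropic vectors $w$. The terms with $w=0$ are $N(\A)$-invariant, and do not contribute. The non-zero isotropic vectors form the $\Un(W)(\Q)$-orbit of $e$, whose stabilizer is $R=N_W\rtimes\Un(W_0)$, with $N_W$ unipotent. For $w=e$, the group $N$ acts on the term indexed by $\xi$ through a character that determines $\xi$. So integration against $\overline\chi$ leaves a single $\xi\neq0$.

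This vector identifies $N_W$ with the Heisenberg group of $V_0\otimes W_0$. Thus $\omega_0$ becomes a representation of $R(\A)$, with theta functions $\theta_0(\,\cdot\,;\phi_0)$. We obtain the absolutely convergent integral
\begin{equation}\label{eq:unfold}
F_\chi(x,1)=\int_{R(\A)\backslash\Un(W)(\A)}J\bigl((\omega(g')(\phi_\infty\otimes\phi))(e,\xi),\ g'\Phi\bigr)\,dg',
\end{equation}
where, for a scalar-valued cusp form $\Psi$,
\[J(\phi_0,\Psi)=\int_{[R]}\theta_0(s;\phi_0)\overline{\Psi(s)}\,ds,\]
and the components in $\rho$ are contracted in \eqref{eq:unfold}.

\emph{Step 2: the archimedean factor.} We have $\fr u(W)_\C=\fr n_{W,\C}+\fr k'+\fr p^-$. The intersection $\fr n^-=\fr n_{W,\C}\cap(\fr k'+\fr p^-)$ is two-dimensional. Order the basis of $W^+$ so that its second and third vectors span $W_0$. Then $\fr n^-$ is spanned by two elements, each the sum of root vectors for $\epsilon_1-\epsilon_j$ and $\epsilon_4-\epsilon_j$, with $j=2,3$. Hence $\fr n^-$ preserves $\Lambda$ and kills its highest weight vector $u_0$. Since $V_0\subset V^+$, it also kills the vacuum of $\omega_{0,\infty}$, and its complex conjugate acts by the creation operators.

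Consider a continuous $R(\R)$-invariant sesquilinear form on $\omega_{0,\infty}\times\Pi'$. As $\Lambda$ generates $\Pi'$ under $\fr n_{W,\C}$, the form is determined by its restriction to $\omega_{0,\infty}\times\Lambda$. Moving the creation operators to the second variable, we see that it is determined by its restriction to $\{1\}\times\Lambda$. Under $\Un(W_0)(\R)$, the vacuum transforms by a character, whereas $\Lambda$ is a sum of twists of $\Sym^j\C^2$, $0\leq j\leq\ell-2$, with $\C u_0$ as its only one-dimensional summand. So the form is determined by its value at $(1,u_0)$.

It follows that $J=J_\infty\otimes J_f$, where $J_\infty$ is fixed and
\[J_f(\phi_0,\Phi)=J(1\otimes\phi_0,\Phi_0),\qquad\phi_0\in\omega_{0,f}.\]
Here $\Phi_0$ is the scalar component of $\Phi$ corresponding to $u_0$. By Fubini's theorem, $F_\chi^\flat(x,1)$ is a fixed constant times
\begin{equation}\label{eq:finite}
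\int_{R(\A_f)\backslash\Un(W)(\A_f)}J_f\bigl((\omega(g')\phi)(e,\xi),\ g'\Phi\bigr)\,dg'.
\end{equation}

\emph{Step 3: algebraicity of $J_f$.} Let $\Phi$ and $\phi_0$ be algebraic. Let $\Phi_{0,\xi}$ be the component of $\Phi_0$ on which the center of $N_W$ acts as it does on $\omega_0$. Its restriction to $[N_W]$ is killed by $\fr n^-$. By the Stone--von Neumann theorem, it equals $\theta_0(\,\cdot\,;1\otimes\phi')$ for a unique $\phi'\in\omega_{0,f}$.

For $n\in N_W(\A_f)$, the restriction of $n\Phi_0$ to $\SU(Ee\oplus Ee')\simeq\SL_2$ is a holomorphic elliptic modular form of a fixed weight. It has algebraic values on the whole Hecke orbit of a CM point. By the classical theory and Lemma \ref{lem:linear}, it is a fixed constant times a form with algebraic $q$-expansion. The number $\Phi_{0,\xi}(n)$ is one term of this expansion, of fixed index and at a fixed point. So these numbers are algebraic up to a fixed constant.

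The maps $\phi'\mapsto\theta_0(n;1\otimes\phi')$, for $n\in N_W(\A_f)$, are jointly injective. By Lemmas \ref{lem:CM}(2) and \ref{lem:linear}, the vector $\phi'$ is therefore algebraic up to a fixed constant. The same holds for the integral of $\theta_0(\,\cdot\,;1\otimes\phi_0)\overline{\Phi_0}$ over $[N_W]$, which is a fixed multiple of $\ip{\phi_0}{\phi'}$. The remaining integral over $[\Un(W_0)]$ is a finite sum of such terms for translates of $\Phi$ and $\phi_0$, with rational weights. Hence $J_f(\phi_0,\Phi)$ is algebraic up to a fixed constant.

\emph{Step 4: the integral \eqref{eq:finite} is a finite sum.} Modulo $R(\A_f)$, write $g'=m(\alpha)k$, where $k$ lies in a fixed compact set and $m(\alpha)e=\alpha e$ with $\alpha\in\A_{E,f}^\times$. The first argument of $J_f$ vanishes unless $\alpha^{-1}$ lies in a compact subset of $\A_{E,f}$, because $\phi$ has compact support. The $\xi$-component of $g'\Phi$ vanishes on $R(\A)$ unless $\alpha\overline\alpha$ lies in a compact subset of $\A_f$, because $\Phi$ is fixed by an open subgroup. Together these conditions bound both $\alpha$ and $\alpha^{-1}$. So the integrand is locally constant with compact support, and the proposition follows from Step 3.
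\end{proof}

\subsection{Comparison of the two constants}
To compare $c_H$ and $c_N$, we need one form for which both sides can be computed.

\begin{prop}\label{prop:test}
There exists $F_0\in S$ such that $(gF_0)|_H\in M(H)^{\ar}$ for all $g\in\Un(V)(\A_f)$, and such that some Fourier coefficient of $F_0$ is a non-zero algebraic number.
\end{prop}
\begin{proof}
Let $v_1,v_2$ be orthonormal coordinates on $V^+_\R$ along $b+b'$ and $V_0$. Let $p:V^+_\R\to\VV$ be the equivariant harmonic polynomial of bidegree $(\ell,\ell)$ normalized by
\[|z_x|\bigl(p(v),z_x^\ell\bigr)=p_0(v_1,v_2):=\sum_{j=0}^\ell(-1)^j\binom\ell j^2|v_1|^{2j}|v_2|^{2\ell-2j}.\]
It is defined over $\Qb$. We regard $V$ as a quadratic space of signature $(4,2)$. For an algebraic $\phi\in\mathcal S(V(\A_f))$ and $\tau=u+iy$, the Siegel theta function
\[\vartheta(\tau,g)=y\sum_{v\in V}\phi(g_f^{-1}v)\,p(v_g^+)\exp\bigl(2\pi i(\tau|v_g^+|^2-\overline\tau|v_g^-|^2)\bigr)\]
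has weight $2\ell+1$. Here $v_g^\pm$ are the components of $g_\infty^{-1}v$. For an elliptic cusp form $f$ of weight $2\ell+1$ with algebraic coefficients, and a common level $\Gamma$, define
\[F_0^x(g)=\int_{\Gamma\backslash\fr H}\vartheta(\tau,g)\overline{f(\tau)}\,y^{2\ell-1}\,du\,dy.\]
This is the theta lift of a cusp form on $\Un(1,1)$ with Harish-Chandra parameter $(\ell;-\ell)$, obtained by extending $f$; compare \cite{HMY}. The archimedean lift is $\Pi_\ell$ by \cite{Li,Pa}. There is no lift to $\Un(V_0)$, since $0$ is not an entry of the parameter. Hence $F_0\in S$.

Writing $g\phi$ as a sum of products $\phi^+\otimes\phi^-$, we find that $F_0(x,hg)$ is a sum of integrals
\[\int_{\Gamma'\backslash\fr H}\vartheta^+(\tau,h)\,\overline{f(\tau)\vartheta^-(\tau)}\,y^{2\ell}\,du\,dy\]
with rational coefficients. Here $\vartheta^+$ and $\vartheta^-$ are holomorphic theta series of weights $2\ell+2$ and $1$, with algebraic coefficients. The quadratic space $V^+$ is similar to $B$, with $H$ acting by left multiplication. By the Eichler--Shimizu correspondence, the $\sigma$-component of $\vartheta^+$ involves only newforms with the same adjoint $L$-function as $f_\sigma$. Its Petersson product with $f\vartheta^-$ therefore lies in $\|f_\sigma\|^2\Qb$, by \eqref{eq:rankin} and \cite{Sh76}. This proves the first assertion.

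For the second, we choose the data and unfold as in \cite[\S7]{Bo}. Write $v=\alpha b+\beta+\gamma b'$, and apply Poisson summation in $\alpha$, with dual variable $\delta$. Then $\SL_2$ acts linearly on the pairs $(\delta,\gamma)\in E^2$. Fix $\beta_0\in V_0$ such that $m=|\beta_0|^2$ is a positive integer, and choose $f$ with $m$th coefficient $1$. Take $L\geq3$ sufficiently divisible and $\Gamma=\Gamma_1(L)$. Choose $\phi$ so that its partial Fourier transform is the characteristic function of the conditions
\[(\delta,\gamma)\equiv(1,0)\bmod L\widehat{\mathcal O}_E,\qquad\beta\in\widehat{\mathcal O}_E\beta_0.\]

Integration over $[Z]$ leaves the pairs with $\gamma\overline\delta\in\Q$. These are the pairs $\varepsilon\cdot(d,c)$, with $c,d$ coprime integers and $\varepsilon\in\mathcal O_E$ determined up to sign, such that $L\mid c$ and $\varepsilon d\equiv1\bmod L$. An element of $\Gamma_0(L)$ moves such a pair to $(\varepsilon,0)$. Then $N$ acts on the term $(\varepsilon,0,\beta)$ through the character indexed by $\overline\varepsilon\beta$. Let $\chi$ be the character indexed by $\beta_0$. If $\overline\varepsilon\beta=\beta_0$, then $\varepsilon$ is a unit, and the congruence forces $\varepsilon=\pm1$. So a single $\Gamma$-orbit contributes to $F_{0,\chi}$.

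The element $a_t$ sends $b$ to $tb$ and $b'$ to $t^{-1}b'$. Unfolding the orbit and integrating over $u$, we get
\begin{equation}\label{eq:testint}
t^{2\ell+2}F_{0,\chi}^\flat(a_tx,1)=C\int_0^\infty I(y)\,e^{-4\pi my}\,y^{2\ell}\,dy,
\end{equation}
where $C\in\Q^\times$ compares the self-dual and Lebesgue measures on $\C$, and
\[I(y)=\int_\C p_0\Bigl(\frac\alpha{\sqrt2\,t},\sqrt m\Bigr)e^{-2\pi y|\alpha|^2/t^2}e^{4\pi i\operatorname{Re}\alpha}\,d^2\alpha.\]
Differentiating $\int_\C e^{-A|\alpha|^2+4\pi i\operatorname{Re}\alpha}d^2\alpha=\frac\pi Ae^{-4\pi^2/A}$ with respect to $A$, we find
\[I(y)=\frac{t^2}{2y}\,e^{-2\pi t^2/y}\sum_{j=0}^\ell\binom\ell j^2\Bigl(\frac{t^2}{2y^2}\Bigr)^jm^{\ell-j}\bigl(1+R_j(y/t^2)\bigr),\]
where the $R_j$ are polynomials without constant term. Substitute $y=ts/\sqrt{2m}$ in \eqref{eq:testint}, and put $\kappa=4\pi\sqrt{2m}$. Using $\int_0^\infty s^{\nu-1}e^{-\frac{\kappa t}2(s+s^{-1})}ds=2K_\nu(\kappa t)$, we obtain
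\[F_{0,\chi}^\flat(a_tx,1)=2^{-\ell}C\sum_{j=0}^\ell\binom\ell j^2K_{2\ell-2j}(\kappa t)+O\bigl(t^{-1}K_0(\kappa t)\bigr)\qquad(t\to\infty).\]
By Theorem \ref{thm:whit}, the left side equals $a_\chi(F_0;x,1)K_0(t\kappa_\chi(1))$. Since $K_\nu\sim K_0$ at infinity, we conclude that $\kappa_\chi(1)=\kappa$ and
\[a_\chi(F_0;x,1)=2^{-\ell}\binom{2\ell}\ell C\in\Q^\times.\qedhere\]
\end{proof}

Putting the four propositions of this section together, we obtain the result for $\Un(2,1)$.

\begin{thm}\label{thm:U21}
Let $S^{\ar}$ be the set of $F\in S$ such that $(gF)|_H\in M(H)^{\ar}$ for all $g\in\Un(V)(\A_f)$.
\begin{enumerate}
\item $S^{\ar}$ is a $\Qb$-structure on $S$, and its elements have algebraic Fourier coefficients.
\item If $F\in S$ lies in a sum of globally generic representations and has algebraic Fourier coefficients, then $F\in S^{\ar}$.
\end{enumerate}
\end{thm}
\begin{proof}
The maps $F\mapsto(gF)|_H$ are jointly injective, because $\Un(V)(\Q)$ is dense in $\Un(V)(\R)$. So Propositions \ref{prop:span} and \ref{prop:values} show that $c_H\neq0$. By Lemma \ref{lem:linear}, $S^{\ar}=c_H^{-1}\mathcal T$, and this is a $\Qb$-structure. By Proposition \ref{prop:fourier}, the coefficients of its elements lie in $c_Nc_H^{-1}\Qb$. It contains the form $F_0$ of Proposition \ref{prop:test}, so $c_Nc_H^{-1}\in\Qb^\times$. This proves (1).

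By multiplicity one, the sum of the globally generic submodules is a sum of isotypic components, and the Fourier coefficients are jointly injective on it. It is therefore spanned by elements of $S^{\ar}$, and (2) follows from (1) and Lemma \ref{lem:linear}.
\end{proof}

\section{Special values on a general quaternionic group}\label{sec:general}

\subsection{Descent to $\SU(2,1)$}
Keep the notation of Section \ref{sec:U21}, and put $G_1=\SU(V)$, with maximal unipotent subgroup $N_1$. Any $F_1\in S_\ell(G_1)$ extends to $\Un(V)$. To see this, choose a compact open subgroup $U\subset\Un(V)(\A_f)$ such that $U\cap G_1(\A_f)$ fixes $F_1$ and $\det U$ contains no non-trivial root of unity of $E$. Set
\[\widetilde F_1(\gamma y,\gamma gk)=\gamma F_1(y,g),\qquad\gamma\in\Un(V)(\Q),\ g\in G_1(\A_f),\ k\in U,\]
and extend by zero. Then $\widetilde F_1\in S$. Since $\Un(V)(\Q)=\Un(V_0)(\Q)G_1(\Q)$, and $\Un(V_0)$ fixes $x$ and $z$, the non-zero Fourier coefficients of $\widetilde F_1$ are Fourier coefficients of $F_1$.

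\begin{lemma}\label{lem:oneprime}
Let $q$ be a prime and $F_1\in S_\ell(G_1)$. The following conditions are equivalent, and they imply that $F_1$ has algebraic Fourier coefficients:
\begin{enumerate}
\item[(a)] $(gF_1)|_H\in M(H)^{\ar}$ for all $g\in G_1(\Q_q)$;
\item[(b)] $(gF_1)|_H\in M(H)^{\ar}$ for all $g\in G_1(\A_f)$;
\item[(c)] $F_1$ is the restriction of an element of $S^{\ar}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (c) implies (b), and (b) implies (a). By Theorem \ref{thm:U21}(1), the forms in (c) span $S_\ell(G_1)$ and have algebraic coefficients. By strong approximation, $G_1(\Q)G_1(\Q_q)$ is dense in $G_1(\A)$, so the maps in (a) are jointly injective. Lemma \ref{lem:linear} now shows that (a) implies (c).
\end{proof}

The next lemma removes the non-generic components, uniformly in the level at $q$.

\begin{lemma}\label{lem:average}
Let $q$ be a prime that splits in $E$, let $U_1\subset G_1(\A_f^q)$ be a compact open subgroup, and let $\chi_1\neq1$ be a character of $[N_1]$. There exist a finite set $\Sigma$ of primes different from $q$, and a compact open subgroup $N_0\subset N_1(\Q_\Sigma)$, with the following property. If $F_1\in S_\ell(G_1)$ is fixed by $U_1$ and has algebraic Fourier coefficients, then
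\[\mathcal EF_1:=\frac1{\operatorname{vol}(N_0)}\int_{N_0}\overline{\chi_1(n)}\,nF_1\,dn\]
satisfies the conditions of Lemma \ref{lem:oneprime}.
\end{lemma}
\begin{proof}
Choose a compact open subgroup $U^q=\prod_{v\neq q}U_v$ of $\Un(V)(\A_f^q)$ whose intersection with $G_1$ lies in $U_1$. We construct $\widetilde F_1$ using $U^qU_q$, with $U_q$ small enough. Let $\Sigma$ be the set of non-split primes $v$ that ramify in $E$ or at which $U_v$ is not hyperspecial.

For $v\in\Sigma$, only finitely many non-generic irreducible representations of $\Un(V)(\Q_v)$ have a $U_v$-fixed vector. Indeed, such a representation is supercuspidal or a constituent of a reducible principal series, and both kinds are finite in number at a given level \cite{Ke}. Their twisted Jacquet modules vanish. So the average against $\overline{\chi_1}$ over a large compact open subgroup of $N_1(\Q_v)$ kills all their $U_v$-fixed vectors. Let $N_0$ be the product of these subgroups.

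Let $\pi$ be a representation in which $\mathcal E\widetilde F_1$ has a non-zero component. Then $\pi_v$ is generic for $v\in\Sigma$ and for $v=\infty$. At a split prime, $\pi_v$ is generic because the base change of $\pi$ is. At an inert prime outside $\Sigma$, it is unramified with generic base change, so it is a full principal series \cite{Ke} and is again generic. Now the packet of $\pi$ has a globally generic member \cite{GJR}, and each local packet has at most one generic member \cite{GRS}. By multiplicity one, $\pi$ is globally generic. Since $\mathcal E\widetilde F_1$ has algebraic coefficients, it lies in $S^{\ar}$ by Theorem \ref{thm:U21}(2).
\end{proof}

\subsection{Varying the subgroup}
We return to a general $G$, and fix a special point $x$ with $H=H_x$. For a prime $q$, consider the $\Qb$-vector space
\[\mathcal K_q=\{F\in S_\ell(G):(gF)|_H\in M(H)^{\ar}\text{ for all }g\in G(\Q_q)\}.\]

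\begin{prop}\label{prop:stable}
The space $\mathcal K_q$ is stable under $G(\A_f)$. In particular, it does not depend on $q$.
\end{prop}
\begin{proof}
Let $Z'$ be a $G(\Q)$-conjugate of $Z$, and let $G_1$ be attached to $x$ and $Z'$. Let $F\in\mathcal K_q$ and $g\in G(\Q_q)$. The form $(gF)|_{G_1}$ is cuspidal by Proposition \ref{prop:restrict}. It satisfies condition (a) of Lemma \ref{lem:oneprime}, and hence condition (b). Thus $(g_1gF)|_H\in M(H)^{\ar}$ for all $g_1\in G_1(\A_f)$. As $G(\Q_q)$ is normal in $G(\A_f)$, this means that $g_1F\in\mathcal K_q$.

So $\mathcal K_q$ is stable under $Z'(\Q_p)$, for every $Z'$ and every prime $p$. The closed subgroup of $G(\Q_p)$ generated by these groups is normalized by the dense subgroup $G(\Q)$. It is therefore normal, and it is not central. By the Kneser--Tits theorem it is all of $G(\Q_p)$ \cite[Chapter 7]{PR}. The proposition follows, since the action of $G(\A_f)$ is smooth.
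\end{proof}

\subsection{The main theorem}
We denote the common value of the spaces $\mathcal K_q$ by $S_\ell(G)^{\ar}_x$. Let $S_\ell(G)^0$ be the space of cusp forms whose Fourier coefficients all vanish. The following is a restatement of Theorem \ref{thm:intro}.

\begin{thm}\label{thm:main}
Let $\ell\geq2$, and let $x$ be a special point.
\begin{enumerate}
\item If $F\in S_\ell(G)$ is orthogonal to $S_\ell(G)^0$ and has algebraic Fourier coefficients, then $F\in S_\ell(G)^{\ar}_x$.
\item Every element of $S_\ell(G)^{\ar}_x$ has algebraic Fourier coefficients.
\end{enumerate}
\end{thm}
\begin{proof}
Let $G_1$ and $E$ be attached to $x$ and $Z$. For $n\in N(\A_f)$ and $g\in G(\A_f)$, formula \eqref{eq:restrict} gives
\begin{equation}\label{eq:invert}
a_{\chi_1}\bigl((ngF)|_{G_1};x,1\bigr)=\sum_{\chi|_{N_1}=\chi_1}\chi(n)\,a_\chi(F;x,g).
\end{equation}
The sum is finite, and the $\chi$ restrict to distinct characters of $N(\A_f)$ with algebraic values. If $F\in S_\ell(G)^{\ar}_x$, the left side is algebraic for all $n$, by Lemma \ref{lem:oneprime}. The linear independence of characters then gives (2).

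For (1), let $\mathcal A$ be the $\Qb$-space of forms satisfying its hypotheses. It is stable under $G(\A_f)$. The Fourier coefficients are jointly injective on the orthogonal complement of $S_\ell(G)^0$. So $\mathcal A\otimes_{\Qb}\C$ embeds in $S_\ell(G)$ by Lemma \ref{lem:linear}, and $\mathcal A$ is semisimple. Choose a prime $q$ that splits in $E$. By Proposition \ref{prop:stable}, it suffices to show that every irreducible submodule $\mathcal A'$ of $\mathcal A$ contains a non-zero element of $\mathcal K_q$.

By \eqref{eq:invert}, we can find $F\in\mathcal A'$ and $\chi_1\neq1$ with $a_{\chi_1}(F|_{G_1};x,1)\neq0$. Let $U_1\subset G_1(\A_f^q)$ be a compact open subgroup fixing $F$, and let $\mathcal E$ be the operator of Lemma \ref{lem:average}. Then $\mathcal EF$ lies in $\mathcal A'$. It is non-zero, because $\mathcal E$ does not change the chosen coefficient.

Let $g\in G(\Q_q)$. The form $(gF)|_{G_1}$ is fixed by $U_1$, and has algebraic coefficients by Proposition \ref{prop:restrict}. Moreover,
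\[(g\,\mathcal EF)|_{G_1}=\mathcal E\bigl((gF)|_{G_1}\bigr).\]
By Lemma \ref{lem:average}, the restriction of this form to $H$ lies in $M(H)^{\ar}$. Hence $\mathcal EF\in\mathcal K_q$.
\end{proof}

\section{Transcendence of special values}\label{sec:trans}

A scalar-valued arithmetic holomorphic form needs only one period on the Hecke orbit of a CM point. We now show that the quaternionic case is different. For $\ell$ large, the quaternionic discrete series $\Pi$ of $G(\R)$ with lowest $K$-type $\VV_x$ is integrable. This is because its Harish-Chandra parameter grows along the root of $H_x$, which is orthogonal to no non-compact root.

\begin{prop}\label{prop:onto}
If $\Pi$ is integrable and $x$ is special, then the restriction map $S_\ell(G)\to M(H)$ is surjective.
\end{prop}
\begin{proof}
Let $c(g)\in\operatorname{End}(\VV_x)$ be the compression of $\Pi(g^{-1})$ to the lowest $K$-type. Fix $v\in\VV_x$ and a compact open subgroup $U_H\subset H(\A_f)$. Choose a decreasing sequence of compact open subgroups $U_j\subset G(\A_f)$ with intersection $U_H$. The Poincar\'e series
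\[P_j^x(g)=\sum_{\gamma\in G(\Q)}\mathbf 1_{U_j}(\gamma g_f)\,c(\gamma g_\infty)v\]
converge absolutely and define elements of $S_\ell(G)$. By dominated convergence, $P_j|_H$ tends to the function
\[h\longmapsto\sum_{\gamma\in H(\Q)}\mathbf 1_{U_H}(\gamma h)\,\gamma^{-1}v.\]
The convergence takes place in the finite-dimensional space $M(H)^{U_H}$, so the limit lies in the image. These limits and their translates span $M(H)$.
\end{proof}

\begin{cor}\label{cor:trans}
Let $G$ be one of the groups of type $F_4$, $E_6$, $E_7$ or $E_8$ and rational rank four considered in \cite{Po24}. Let $x$ be special, and let $\ell$ be so large that $\Pi$ is integrable.
\begin{enumerate}
\item Restriction maps the cusp forms with algebraic Fourier coefficients onto $M(H)^{\ar}$.
\item There is a cusp form $F$ with algebraic Fourier coefficients such that the coordinates of the values $F(x,h)$, $h\in H(\A_f)$, do not all lie in $\Omega\Qb$ for any $\Omega\in\C$.
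\end{enumerate}
\end{cor}
\begin{proof}
Here $S_\ell(G)^0=0$, and the forms with algebraic coefficients make up a $\Qb$-structure on $S_\ell(G)$ \cite[Theorem 1.1 and \S3.2]{Po24}. By Theorem \ref{thm:main}, restriction maps it into the $\Qb$-structure $M(H)^{\ar}$. So (1) follows from Proposition \ref{prop:onto}.

For (2), choose distinct imaginary quadratic fields $E_1,E_2$ in which all the primes ramified in $B$ are inert. For $i=1,2$, choose a newform $f_i$ of weight $2\ell+2$ with CM by $E_i$ which is supercuspidal at these primes. It gives a constituent $\sigma_i$ of $M(H)$. By \eqref{eq:rankin} and Damerell's theorem \cite{Da},
\[\|f_i\|^2\in(\varpi_i/\pi)^{4\ell+2}\,\Qb^\times,\]
where $\varpi_i$ is a non-zero period of an elliptic curve over $\Qb$ with CM by $E_i$. The two curves are not isogenous, so $\varpi_1/\varpi_2$ is transcendental by Schneider's theorem \cite{Sc}. Hence $\|f_1\|^2/\|f_2\|^2$ is transcendental, and in particular $\sigma_1\not\simeq\sigma_2$.

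By (1), there is a form $F$ with algebraic coefficients such that $F|_H=\|f_1\|^2\varphi_1+\|f_2\|^2\varphi_2$, with $0\neq\varphi_i\in M(H,\Qb)_{\sigma_i}$. If $\Omega^{-1}F|_H$ had algebraic values, so would its two isotypic components. Both norms would then lie in $\Omega\Qb$, a contradiction.
\end{proof}

\end{document}
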